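\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\bu}{\mathbf u}
\newcommand{\bp}{\mathbf p}
\newcommand{\bs}{\mathbf s}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arsinh}{arsinh}

\title{Brownian motion of inertial particles in a steady cellular flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A small sphere carried by the steady flow with Hamiltonian $H=\sin x\sin y$ is modeled by an ordinary differential equation in $\mathbb R^4$. Simulations going back to 1990 indicate that a sphere denser than the fluid can wander among the cells like a Brownian particle, although the equation has no random term and the fluid motion is integrable.

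We prove this for an open set of parameters. If the Stokes number is slightly above $1$ and the density excess is small, then every absolutely continuous ensemble of particles converges, under diffusive scaling, to the same nondegenerate isotropic Brownian motion. The threshold is sharp: slightly below $1$, almost every particle locks onto a diagonal and leaves with constant mean velocity. The explanation is a reduction of almost all trajectories to an interval map related to Boole's transformation. The proof uses no computer assistance.
\end{abstract}

\section{Introduction and Results}

\subsection{Background}
Without the memory and Fax\'en terms, the Maxey--Riley equation \cite{MR} for a small sphere in the cellular (Taylor--Green) flow is usually written as
\begin{equation}\label{e:MR}
\ddot\bx=-\frac1\eps\big(\dot\bx-\bu(\bx)\big)+\beta\,D\bu\,\bu,
\qquad \bu=(H_y,-H_x),\quad H=\sin x\sin y .
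\end{equation}
Here $\eps$ is the Stokes number, and $\beta=3\varrho_f/(\varrho_f+2\varrho_p)$ is determined by the densities of the fluid and the particle. Aerosols have $\beta=0$ and neutrally buoyant particles have $\beta=1$.

The rigorous theory of long-time motion has dealt with aerosols of small inertia under gravity. Rubin, Jones and Maxey \cite{RJM} proved that they gather on curves. Levi and Okunev \cite{LO} proved that almost every trajectory stays within bounded distance of a ray, whose slope is rational for almost every direction of the force. Both works rest on a two-dimensional attracting manifold, which leaves no room for chaos.

At comparable densities, simulations show something quite different. Crisanti, Falcioni, Provenzale and Vulpiani \cite{CFPV} and Wang, Maxey, Burton and Stock \cite{WMBS} found that heavy particles move chaotically and diffuse, with no external force at all. Pavliotis and Stuart \cite{PS} studied homogenization of \eqref{e:MR} with added noise. Without noise, they observed numerically diffusion for $1/\eps<\beta<1$ and ballistic motion below that range. Recent computations \cite{Nath,Kumar} show that elsewhere the type of motion can depend very irregularly on the parameters and the initial point. We know of no earlier proof of diffusion in \eqref{e:MR} for any parameter values.

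\subsection{Subject of this paper}
We determine the motion of almost every particle near the point $(\eps,\beta)=(1,1)$, where the observed diffusive region begins. We assume that $1-\beta$ is small compared with $|\eps-1|$. The rest of the region $1/\eps<\beta<1$ remains open.

For $\beta=1$ the fluid trajectories are exact solutions of \eqref{e:MR}. Babiano, Cartwright, Piro and Provenzale \cite{BCPP} noticed that a small slip velocity is amplified near the corners of the cells when $\eps>1$. We show that a small excess of density drives almost all particles to the cell boundaries and supplies slip along every edge. Its amplification at the corners then makes the return map expanding.

\subsection{Main results}
\begin{theorem}\label{t:main}
There is $\gamma>0$ with the following property. For every $\eps$ with $0<|\eps-1|<\gamma$ there is $\delta_0>0$, locally uniform in $\eps$, such that the following holds for \eqref{e:MR} when $1-\delta_0<\beta<1$.
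\begin{enumerate}
\item Let $\eps>1$. There is $D=D(\eps,\beta)>0$ such that, for every absolutely continuous probability distribution of $(\bx(0),\dot\bx(0))\in\mathbb R^4$,
\[
n^{-1/2}\,\bx(nt)\longrightarrow\sqrt{2D}\;\mathbf B(t)\qquad(n\to\infty)
\]
in law in $C([0,1],\mathbb R^2)$, where $\mathbf B$ is standard planar Brownian motion. Almost every trajectory satisfies $\bx(t)/t\to0$ and has a positive upper Lyapunov exponent.
\item Let $\eps<1$. Modulo the translations preserving $\bu$, almost every trajectory converges to one of four hyperbolic attracting periodic orbits. It satisfies $\bx(t)=(\pm v,\pm v)\,t+O(1)$, where $v=v(\eps,\beta)>0$, and all four choices of signs occur.
\end{enumerate}
\end{theorem}

Part 2 is a form of the directional locking of \cite{LO} that needs no force. The four orbits persist under weak gravity of any direction, so an open set of heavy particles then travels upward forever. Part 1 shows what replaces locking at larger inertia.

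\subsection{Lorenz maps and walks on the grid}
A particle near the cell boundaries runs along an edge and turns left or right at its end. Let $Z$ be its signed distance from the surface separating the two outcomes, in suitable units. As $\beta\to1$, the passage from one edge to the next becomes
\begin{equation}\label{e:boole}
Z\longmapsto Z-\sgn(Z)\,|Z|^{1/\eps-1}.
\end{equation}
For $\eps$ slightly below $1$ this map has an attracting cycle of period two, which is a zigzag along a diagonal. For $\eps>1$ its derivative exceeds $1$ everywhere, as for Boole's transformation $Z\mapsto Z-1/Z$ \cite{AW}. The approximation fails near $0$ and $\infty$, and typical orbits visit both regions. We therefore construct an exact quotient of the dynamics, in the following class.

\begin{definition}\label{d:lorenz}
Let $I=[-z_*,z_*]$ and $I_\pm=\pm(0,z_*)$. An odd map $f:I\setminus\{0\}\to I$ is a \emph{covering Lorenz map} if
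\begin{enumerate}
\item on each half of $I$, $f$ is $C^1$, $f'>0$ and $1/f'$ is H\"older continuous;
\item for some $n$, $(f^n)'\ge2$ wherever it is defined;
\item $f(0^+)=-z_*$, and $f(y_1)=0$, $f(y_2)=y_1$ for some $0<y_1<y_2<z_*$;
\item every open interval has a forward image containing $I_+$ or $I_-$. Points are discarded when they reach $0$.
\end{enumerate}
\end{definition}

Let $J$ be the rotation by $\pi/2$, and let $\mathcal D$ consist of the four unit vectors along the axes. The map
\[
\hat f(z,e)=\big(f(z),\,\sgn(z)Je\big)
\]
of $I\times\mathcal D$ generates a walk with steps $e_0,e_1,\dots$

\begin{theorem}\label{t:walk}
A covering Lorenz map has an ergodic invariant probability measure with a bounded, almost everywhere positive density. For almost every initial point, $n^{-1}\sum_{j<n}e_j\to0$. There is $\sigma>0$ such that $n^{-1/2}\sum_{j<nt}e_j\to\sigma\mathbf B(t)$ in law, for every absolutely continuous initial distribution on $I\times\mathcal D$.
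\end{theorem}

The resulting attractor is of the geometric Lorenz type introduced in \cite{ABS,W}. Its birth is related to the flip bifurcations studied in \cite{Ry,GH}. See \cite{OT} for a computer-free construction of Lorenz attractors in another equation, and \cite{HM} for limit theorems on such attractors. Theorem~\ref{t:walk} uses standard spectral and martingale methods. The main work lies in the reduction, which has to be global and uniform near a nonhyperbolic equilibrium.

\section{The Hamiltonian flow and the drift across it}
Put $k=1/\eps$, $\delta=1-\beta$, $\lambda=(k,\delta)$ and $\lambda_0=(1,0)$. With the slip $\bp=\dot\bx-\bu$ and $K=\cos x\cos y$, equation \eqref{e:MR} becomes
\begin{equation}\label{e:slip}
\dot\bx=\bu+\bp,\qquad \dot\bp=-(k+D\bu)\bp-\delta\,D\bu\,\bu,\qquad
D\bu=\begin{pmatrix}K&-H\\H&-K\end{pmatrix}.
\end{equation}
The \emph{grid} $H=0$ consists of edges, oriented by $\bu$ and having $H>0$ on their left. The system is invariant under quarter-turns about the cell centers and reflections in the grid lines. These symmetries act transitively on the edges.

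The following lemma, proved in Appendix~\ref{a:drift}, says that heavy particles drift outward across every closed streamline. In it, a dot denotes the derivative along $\bu$.

\begin{lemma}\label{l:drift}
In the cell $(0,\pi)^2$ there is a unique smooth vector field $P$ with $\dot P+P+D\bu\,P=-D\bu\,\bu$. The function $M(h)=\oint_{H=h}\nabla H\cdot P\,dt$ is negative on $(0,1)$, and $\limsup_{h\to1}M(h)/(1-h)<0$.
\end{lemma}

\begin{proposition}\label{p:global}
Let $h_1>0$. If $\lambda$ is close enough to $\lambda_0$ and $\delta>0$, then almost every trajectory has $|\bp|<h_1$ at all large times and $|H|<h_1$ at arbitrarily large times.
\end{proposition}

\begin{proof}
Take $\bx$ modulo $2\pi$. By \eqref{e:MR}, the compact set $|\dot\bx|\le3$ absorbs all trajectories. At $\lambda_0$,
\[
\tfrac12\tfrac{d}{dt}|\bp|^2=-(1+K)p_1^2-(1-K)p_2^2\le0 .
\]
A trajectory with constant $|\bp|>0$ would have $|K|\equiv1$. It would then rest at a corner, which forces $\bp=0$. By LaSalle's principle the stable torus $\bp=0$ attracts the absorbing set uniformly. Continuity in $\lambda$ over a fixed time shows that $\limsup_{t\to\infty}|\bp|$ is uniformly as small as we wish for $\lambda$ near $\lambda_0$.

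By symmetry it remains to consider trajectories that stay in the part $H\ge h_1$ of the cell $(0,\pi)^2$. Let $S$ interchange the two coordinates, so that $S\,D\bu\,S=-D\bu$. At $\lambda_0$ the slip evolves by $e^{-t}S\,D\varphi^tS$, where $\varphi^t$ is the flow of $\bu$. Hence the disc $\{\bp=0,\ H\ge h_1/2\}$ has normal exponents $-1$ and tangential exponents $0$.

Apply Fenichel's theorem \cite{F71}, after the usual modification near the boundary of the disc. It gives a $C^4$ family of locally invariant graphs $\bp=\bp(\bx,\lambda)$ containing all complete orbits with $H\ge h_1$ and small $\bp$. The graph is $\bp=0$ for $\delta=0$, and invariance gives $\partial_\delta\bp=P$ at $\lambda_0$.

Consider the return map of the reduced planar flow to the ray $(\pi/2,\pi/2-a)$, $a\ge0$. Its displacement is $\delta\,d(a,\lambda)$, where $d$ is $C^1$, $d(0,\lambda)=0$ and $d(a,\lambda_0)=-M(\cos a)/\sin a$. Lemma~\ref{l:drift} gives $d\ge ca$ with $c>0$, first at $\lambda_0$ and then nearby. So the center is the only complete orbit in the region, and it is a repelling focus within the graph. Its stable manifold has dimension two and measure zero.
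\end{proof}

\section{From particle dynamics to an interval map}

\subsection{Poincar\'e map}
For each edge, take the section on which $\bx$ lies on the perpendicular through the midpoint, with $H$ and $\bp$ small. The orientation-preserving symmetries identify these sections. Let $\cP$ be the map from one section to the next. Primes on coordinates denote their values after applying $\cP$, and $g^t$ denotes the flow of a vector field $g$ on an interval.

\begin{proposition}\label{p:corner}
For $\lambda$ near $\lambda_0$ there are coordinates $(z,\alpha,q)$ on the section, jointly $C^4$ with $\lambda$ and vanishing when $H=\delta=0$ and $\bp=0$, with the following properties. Write $r=|z|$. The particle turns left if $z>0$ and right if $z<0$. After a time comparable to $\log(1/r)$ it reaches the next section at
\begin{equation}\label{e:corner}
\begin{aligned}
z'&=z-\sgn(z)\,\Xi+E_1,\\
\alpha'&=\alpha_0+\Xi^2a_1(\Xi)+E_2,\qquad\quad \Xi=g^{\log(1/r)}(\alpha),\\
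q'&=\sgn(z)\,\Xi\,a_2(\Xi)+E_3 .
\end{aligned}
\end{equation}
The functions $g,a_1,a_2$ are $C^6$ in their argument and $\lambda$, and
\begin{enumerate}
\item $g$ is odd, $g'''<0$, and $\kappa:=g'(0)=1-k+O(\delta)$;
\item $\alpha_0=\big(\pi^2/8+O(|\lambda-\lambda_0|)\big)\delta$;
\item $E$ and its derivatives of order at most $3$ in $(\log r,\alpha,q,\lambda)$ are $O(r^{0.9})$, and $E=0$ when $\alpha=q=\delta=0$;
\item $\cP$ commutes with $(z,\alpha,q)\mapsto(-z,\alpha,-q)$;
\item the trajectories that meet $z=0$, or stay forever near a corner with small $\bp$, form a null set.
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{a:corner}. The quantity $\Xi$ measures how far the particle overshoots the corner. If $\kappa>0$, it saturates as $r\to0$ at the positive zero $\xi_*\asymp\sqrt\kappa$ of $g$. This zero corresponds to an equilibrium on the edge, at which drag balances the pressure force. Such equilibria were noted in \cite{Kumar}.

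\subsection{Construction of the interval map}
Constants are chosen in the following order. First comes a small $r_0$. Then we take $k\ne1$ close to $1$, so that $|\kappa|\le0.01$ and $\sqrt{|\kappa|}\ll r_0$. Finally $\delta>0$ is taken small. The letter $C$ denotes constants independent of $r_0,k,\delta$. The symbol $o(1)$ refers to $\delta\to0$ and is locally uniform in $k\ne1$. Define
\begin{gather*}
\ell=\alpha_0^{1/(1+\kappa)},\qquad \rho=\sqrt{z^2+\ell^2},\qquad
\zeta=\Big(\frac{\alpha-\alpha_0}{\rho^{3/2}},\ \frac q{\rho^{3/4}}\Big),\\
V=r+\rho^{5/4}|\zeta|,\qquad Q=\{|\zeta|\le1,\ V\le r_0\},
\end{gather*}
where $|\zeta|$ is the maximum norm. Put $r_1=\ell^{3/4}$. The \emph{inner zone} of $Q$ is $r\le r_1$, and the \emph{outer zone} is $r>r_1$.

\begin{proposition}\label{p:trap}
\leavevmode
\begin{enumerate}
\item $\cP$ maps $Q\setminus\{z=0\}$ into $Q$. Almost every trajectory enters the inner zone.
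\item In the inner zone, $\alpha=(1+o(1))\alpha_0$ and $z'=\sgn(z)\big(r-(1+o(1))\Xi\big)$. If $\kappa<0$, then also $\Xi=(1+o(1))\alpha_0r^{-\kappa}$.
\item Let $Z=z/\ell$. As $\delta\to0$, $Z'$ converges to \eqref{e:boole} and $\zeta'$ to $0$, in $C^1$ on compact subsets of $\{Z\neq0,\ |\zeta|\le1\}$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p:quotient}
Let $\kappa>0$. There is a $C^1$ submersion $\Pi:Q\cap\{r\le r_0/2\}\to\mathbb R$, having the sign of $z$, whose level sets are uniformly contracted by $\cP$. There is a covering Lorenz map $f$ of an interval $I$ such that $\Pi\circ\cP=f\circ\Pi$ on $\Pi^{-1}(I)$, and $\Pi^{-1}(I)$ contains the inner zone.
\end{proposition}

Both propositions are proved in Section~\ref{s:estimates}.

\subsection{Proof of Theorem~\ref{t:main}}
\emph{Part 1.} Almost every trajectory enters $\Pi^{-1}(I)$. From then on, let $t_n$ be the times at which it crosses the sections, and let $e_n$ be the directions of the edges. The pairs $(\Pi,e_n)$ form an orbit of $\hat f$. Their initial distribution is absolutely continuous, since $\Pi$ and the projections along the flow are submersions. Moreover,
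\begin{equation}\label{e:position}
\bx(t)=\bx(t_0)+\pi\sum_{j<n}e_j+O(1)\qquad\text{for }t_n\le t\le t_{n+1}.
\end{equation}

We claim that $t_n/n$ tends almost surely to a constant $\bar\tau\in(0,\infty)$. If $\phi$ is continuous on $Q$, then for large $N$ the function $\phi\circ\cP^N$ is uniformly close to a bounded function of $\Pi$. By ergodicity of $f$, the Birkhoff averages of $\phi$ converge to one constant on almost every level set of $\Pi$. This applies to $\min(\tau,A)$, where $\tau$ is the passage time and $A$ is any constant. The time $\tau$ is bounded by a multiple of $1+\big|\log|\Pi|\big|$, which is integrable because the invariant density is bounded. Letting $A\to\infty$ proves the claim.

Now \eqref{e:position}, Theorem~\ref{t:walk} and the random change of time \cite[\S14]{B} give the Brownian limit, with $2D=\pi^2\sigma^2/\bar\tau$. They also give $\bx(t)/t\to0$. The Lyapunov exponent is positive because $(f^n)'$ grows exponentially and $t_n\sim\bar\tau n$.

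\emph{Part 2.} Put $\nu=k-1>0$, $R=r/\ell$ and $G(R)=|R-R^\nu|$. In the inner zone, Proposition~\ref{p:trap} gives
\[
R'=\big|R-(1+o(1))R^{-\kappa}\big|,\qquad -\kappa=\nu+o(1).
\]
Thus $R'\le R-\frac12$ for $R\ge2$, and $R'\ge2R$ for small $R$. On $(0,2]$ we have $R'=G(R)+o(1)$. Choose $R_1$ with $\max_{[0,2]}G<R_1<1$, and then a small $R_0>0$. Then $G$ maps $[R_0,R_1]$ into its interior, and almost every trajectory ends up in this interval. There $z$ changes sign at each step.

If $G(a)=b$ and $G(b)=a$ in $(0,1)$, then $a^\nu=a+b=b^\nu$, so $a=b$. For a continuous map of a compact interval with no cycle of least period two, every orbit converges to a fixed point \cite{Co}. Here the only fixed point is $R_*=2^{-1/(1-\nu)}$, and $G'(R_*)=2\nu-1\in(-1,0)$. By compactness, for small $\delta$ the true orbit enters a fixed small neighborhood of $R=R_*$.

There $\cP$, followed by the reflection, is a contraction by Proposition~\ref{p:trap}(3). Its fixed point gives an attracting zigzag orbit, with displacement $\pi(e+Je)$ per period, for each $e\in\mathcal D$. The four periods agree by symmetry, and exponential convergence gives the bounded remainder. \qed

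\section{Walks driven by Lorenz maps}
Here we prove Theorem~\ref{t:walk}. Regard $\hat f$ as an interval map with eight branches, and let $\mathcal L$ be its transfer operator. By conditions 1 and 2 of Definition~\ref{d:lorenz}, Keller's theorem \cite[\S3]{K} gives a Banach space $\mathcal B\subset L^\infty$ and an integer $n$ with these properties.
\begin{itemize}
\item $\mathcal B$ is stable under multiplication by step functions. Each probability density in $\mathcal B$ is essentially bounded away from zero on some interval.
\item $\hat f^n$ has finitely many ergodic invariant densities, all in $\mathcal B$. The operators $\mathcal L^{nj}$ converge exponentially in norm to a projection onto their span.
\end{itemize}

\textbf{Ergodicity.} By condition 3 and oddness,
\[
\hat f^2(I_+\times\{e\})\supset I_+\times\{e\},\qquad \hat f^3(I_+\times\{e\})\supset I_+\times\{Je\}.
\]
With condition 4, it follows that every sufficiently late image of an open interval contains $I_+\times\{e,-e\}$ for some $e$.

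If an invariant density is bounded away from zero near a point, the same holds near the images of that point. So each ergodic density of $\hat f^n$ is positive on some $I_+\times\{e,-e\}$. It overlaps its image under $e\mapsto-e$, and therefore equals it. The limiting projection commutes with this involution, so it annihilates all functions that are odd in $e$.

In the same way, every invariant density of $\hat f$ is locally bounded away from zero on $I_\pm\times\mathcal D$. Hence there is only one, say $h$. The corresponding measure $\mu$ is ergodic and invariant under $e\mapsto Je$. The observable $\psi(z,e)=e$ has mean zero. This proves the first two assertions.

\textbf{The invariance principle.} We use Gordin's method \cite{G}. Put $L\phi=\mathcal L(h\phi)/h$. Since $h\psi$ is odd, $\mathcal L^j(h\psi)$ decays exponentially in $\mathcal B$. So $L^j\psi$ decays exponentially in $L^1(\mu)$, and also in $L^2(\mu)$ because $|L^j\psi|\le1$. Set
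\[
\chi=\sum_{j\ge1}L^j\psi\in L^2(\mu),\qquad m=\psi+\chi-\chi\circ\hat f .
\]
Then $Lm=0$, so the functions $m\circ\hat f^j$ are ergodic reverse martingale differences in $L^2$. Their sums satisfy the weak invariance principle with covariance $\int m\otimes m\,d\mu$ \cite[\S4]{KM}. By rotational symmetry this matrix is $\sigma^2\mathrm{Id}$. Since $\chi\circ\hat f^j=o(\sqrt j)$ almost surely, the sums of $\psi$ have the same limit. For an ergodic map, an invariance principle under $\mu$ holds under every probability measure absolutely continuous with respect to $\mu$ \cite{Z}.

\textbf{Nondegeneracy.} Suppose $\sigma=0$, so that $\psi=\chi\circ\hat f-\chi$. By condition 3 there is $z_1\in(0,y_1)$ with $f(z_1)=-z_1$. The function $h\chi$ is bounded, so $\chi$ is essentially bounded on a neighborhood $U$ of $(z_1,e)$. For every $j$, a set of positive measure in $U$ follows this periodic orbit for $2j$ steps and returns to $U$. On that set the sum of $\psi$ equals $j(e+Je)$, which is unbounded in $j$. This is a contradiction. \qed

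\section{Proof of the properties of the Poincar\'e map}\label{s:estimates}
Put $m=|\alpha|+|q|+\delta$ and $j=\partial\Xi/\partial\alpha$. Proposition~\ref{p:corner}(3) gives
\begin{equation}\label{e:E}
|E|+|z\partial_zE|\le Cm\,r^{0.9},\qquad |\partial_{\alpha,q}E|\le Cr^{0.9},
\end{equation}
and $m\le C\rho^{3/4}$ on $Q$. Since $g'(\xi)\le g(\xi)/\xi\le\kappa$,
\begin{equation}\label{e:j}
0<j\le\Xi/\alpha\le r^{-\kappa},\qquad g(\Xi)=j\,g(\alpha),\qquad |\Xi|\le\max\big(|\alpha|,C\sqrt{|\kappa|}\big).
\end{equation}
We also have
\begin{equation}\label{e:linear}
\Xi=(1+o(1))\,\alpha r^{-\kappa}\quad\text{if }0<\alpha\le2\alpha_0\text{ and either }r\ge\ell^2\text{ or }\kappa<0 .
\end{equation}
Indeed, $g(\xi)/\xi=\kappa+O(\xi^2)$, and in both cases $\int\xi^2dt=o(1)$ along the orbit from $\alpha$ to $\Xi$.

\subsection{The trapping region}
\textbf{Inner zone.} Here $\rho\le2\ell^{3/4}$, so
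\begin{equation}\label{e:inner}
\rho^{1.35}\le C\alpha_0 .
\end{equation}
Thus $\alpha=(1+o(1))\alpha_0$. Also $\Xi\ge\alpha r^{0.03}$, whereas $|E|\le C\rho^{1.62}r^{0.03}=o(\Xi)$. Together with \eqref{e:linear}, this proves Proposition~\ref{p:trap}(2).

\textbf{Outer zone.} Here $\ell\le r^{4/3}$. Put
\[
N=\alpha_0r^{-\kappa}+\rho^{5/4}|\zeta|\le Cr^{5/4}.
\]
By \eqref{e:j} and \eqref{e:linear}, $\Xi=(1+o(1))\alpha_0r^{-\kappa}+O(r^{0.24}N)$. Since $m\le Cr^{-1/2}N$, we have $|E|\le Cr^{0.4}N$. So $z'=z(1+O(r^{1/4}))$, and \eqref{e:corner} gives
\[
\rho'^{\,5/4}|\zeta'|\le C\big(r^{-1/4}(\Xi^2+|E|)+r^{1/2}|\Xi|\big)\le Cr^{0.15}N .
\]
It follows that
\begin{equation}\label{e:V}
V'\le V-N/2 .
\end{equation}
For fixed parameters, every stay in the outer zone therefore has bounded length.

\textbf{Invariance.} Throughout $Q$,
\begin{equation}\label{e:size}
\rho+|\Xi|\le C\rho',\qquad |\zeta'|\le C\rho'^{\,0.15}.
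\end{equation}
The first inequality is clear in the outer zone. In the inner zone $\Xi\le2(r+r')$. If $r\ge4\ell$ then $\Xi\le r/3$, and otherwise $\rho\le5\ell\le5\rho'$. The second inequality follows from \eqref{e:corner} and $|E|\le C\rho^{1.65}$. By \eqref{e:j}, the inner zone is mapped into $r\le r_0/4$. With \eqref{e:V} and \eqref{e:size}, this shows that $Q$ is invariant.

\textbf{Absorption.} Apply Proposition~\ref{p:global} with $h_1$ small compared with $r_0$. A particle close to the grid has velocity $\bu+O(h_1)$, and near a corner $\bu$ attracts it to the outgoing edges. So it either stays near a corner forever, or reaches a section with $(z,\alpha,q)$ as small as we wish. The first alternative has measure zero.

The point reached need not satisfy $|\zeta|\le1$. Set
\[
\omega=\max\big(|\alpha-\alpha_0|^{2/3},|q|^{4/3}\big),\qquad \Omega=\max(\omega,\rho),
\]
so that $|\zeta|\le1$ means $\omega\le\rho$. We may assume $\Omega\le r_0/10$, which gives $r'\le r_0/2$. From $|E|\le C\Omega^{1.65}$ and $|\Xi|\le r'+2\Omega$ we obtain
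\[
\omega'\le C\big(r'^{\,4/3}+\Omega^{1.1}\big).
\]
If $\omega'>\rho'$, the first term can be absorbed on the left, and $\Omega'\le\Omega/2$. This cannot go on forever, because $\Omega\ge\ell$. So the orbit enters $Q$, and then the inner zone. This proves Proposition~\ref{p:trap}(1).

\subsection{Cones}
Let $s=\arsinh(z/\ell)$, so that $ds=dz/\rho$. For a tangent vector put $w=|d\zeta|+|\zeta||ds|$. Differentiating \eqref{e:corner} and using \eqref{e:E} and \eqref{e:size}, we get
\begin{equation}\label{e:diff}
\begin{gathered}
d\Xi=-g(\Xi)\frac{dz}z+O(j\rho^{3/2}w),\qquad
|dE|\le Cr^{0.9}\Big(m\frac{|dz|}r+\rho^{3/4}w\Big),\\
dz'=dz-\sgn(z)\,d\Xi+dE_1,\\
|d\zeta'|\le C\big(\rho'^{\,-3/4}|d\Xi|+\rho'^{\,-3/2}|dE|+|\zeta'||ds'|\big).
\end{gathered}
\end{equation}
For $r\asymp\ell$, these formulas and \eqref{e:linear} give Proposition~\ref{p:trap}(3).

From now on $\kappa>0$. Call a tangent vector \emph{unstable} if $|d\zeta|\le|ds|$.

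\begin{lemma}\label{l:cones}
In the coordinates $(s,\zeta)$ we have $|\partial_\zeta\cP|\le Cr_0^{0.15}$. Unstable vectors satisfy
\[
|d\zeta'|\le Cr_0^{0.05}|ds'|,\qquad ds'/ds\ge1/10 .
\]
In the inner zone they also satisfy
\begin{equation}\label{e:gain}
dz'/dz\ge1+\tfrac13\kappa\alpha_0r^{-0.97},
\end{equation}
and $dz'/dz\ge\ell^{-16}$ if $\Xi\ge r_1/2$.
\end{lemma}

\begin{proof}
We have $j\rho^{3/2}\le C\rho'^{\,1.15}$. In the outer zone this follows from $j\le r^{-\kappa}$. In the inner zone it follows from $j\le\Xi/\alpha$ and \eqref{e:inner}. Setting $dz=0$ in \eqref{e:diff} gives the bound on $\partial_\zeta\cP$.

Take an unstable vector in the inner zone. Since $g'\ge-3\kappa$ on $[0,\xi_*]$, we have $j\ge r^{0.03}$. Also $g(\Xi)\ge j\kappa\alpha_0/2$. Compare the two error terms in \eqref{e:diff} with $g(\Xi)|dz|/r$. The ratios are at most
\[
\frac{C\rho^{3/2}}{\kappa\alpha_0}\qquad\text{and}\qquad\frac{C\rho^{3/4}r^{0.87}}{\kappa\alpha_0},
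\]
and both are $o(1)$ by \eqref{e:inner}. Hence
\begin{equation}\label{e:slope}
dz'/dz=1+(1+o(1))\,g(\Xi)/r ,
\end{equation}
which implies \eqref{e:gain}. If $\Xi\ge r_1/2$, then $r^{-0.01}\ge\Xi/\alpha\ge\ell^{-1/5}$. So $r\le\ell^{20}$, and \eqref{e:gain} gives $dz'/dz\ge\ell^{-16}$.

In both zones,
\[
|d\Xi|\le2|dz'|,\qquad |dE|\le C\rho^{0.55}|dz'| .
\]
In the outer zone this is immediate from \eqref{e:diff}, which also gives $dz'/dz=1+O(r^{1/4})$. In the inner zone the first bound follows from the comparison above. For the second, use $|dE|\le C\rho^{3/4}r^{-0.1}|dz|$ and $\rho^2\le2r$ when $r\ge\ell^2$, and use the second ratio when $r\le\ell^2$. Now \eqref{e:diff} and \eqref{e:size} give the bound on $d\zeta'$.

It remains to bound $ds'/ds=(\rho/\rho')\,dz'/dz$. If $|\Xi|\le2\rho$, then $\rho'\le5\rho$ and $dz'/dz\ge1/2$. Otherwise we are in the inner zone. If $\Xi\ge r_1/2$, the bound $\ell^{-16}$ suffices. If $2\rho<\Xi<r_1/2$, then $\rho'\le2\Xi$ and $g(\Xi)\ge\kappa\Xi/2$, while \eqref{e:j} gives $(\ell/r)^\kappa\ge3/2$. Thus \eqref{e:slope} yields $ds'/ds\ge\frac\kappa8(3/2)^{1/\kappa}\ge1$.
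\end{proof}

\subsection{Expansion}
Unstable vectors may shrink during a long stay in the outer zone. We show that the step which starts the stay more than compensates for this.

\begin{lemma}\label{l:expand}
For fixed parameters, unstable vectors grow at a uniform exponential rate. If the initial point has $r\le\ell^2$, then $|dz|$ at every later step is at least three times its initial value.
\end{lemma}

\begin{proof}
For an unstable vector in the outer zone, put
\[
W=\rho^{5/4}\frac{|d\zeta|}{|ds|},\qquad \tilde N=N+W,\qquad \tilde V=V+\frac W2 .
\]
By \eqref{e:diff}, $|d\Xi|\le3\tilde N|ds|$ and $|dE|\le Cr^{0.4}\tilde N|ds|$. Consequently $W'\le Cr^{0.15}\tilde N\le\tilde N/4$ and $dz'/dz\ge1-4\tilde N/r$. By \eqref{e:V}, $\tilde V'\le\tilde V-\frac38\tilde N$. Since $\tilde N/r$ is small and $\tilde V\le\frac98r$,
\[
\log\frac{dz'}{dz}\ge-\frac{5\tilde N}r\ge15\log\frac{\tilde V'}{\tilde V}.
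\]
So any part of one stay in the outer zone multiplies $|dz|$ by at least $(r_1/2)^{15}\ge\ell^{12}$.

A step from the inner zone to the outer zone has $\Xi\ge r_1/2$, so it multiplies $|dz|$ by at least $\ell^{-16}$. Every other inner step expands by \eqref{e:gain}, and by a factor of at least $3$ if $r\le\ell^2$. Since the outer stays have bounded length, both assertions follow.
\end{proof}

\subsection{Proof of Proposition~\ref{p:quotient}}
Appendix~\ref{a:foliation} constructs an invariant $C^{1+b}$ foliation of $Q$, for some $b>0$. It is symmetric under the reflection and has $z=0$ as a leaf. Its leaves are graphs $s=s(\zeta)$ with slope $O(r_0^{0.05})$. Thus $\rho$ changes along a leaf by a factor close to $1$, and Lemma~\ref{l:cones} shows that the leaves are contracted.

Let $\Pi$ be the value of $z$ at which the leaf meets $\zeta=0$, and put $f(z)=\Pi(\cP(z,0))$. This map is odd, and it is increasing on each side of $0$. We check the conditions of Definition~\ref{d:lorenz}.

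\textbf{1. Regularity.} Let $\nu_*=-g'(\xi_*)\in(0,0.03]$. Linearizing $g$ at $\xi_*$ shows that, near $z=0$,
\begin{equation}\label{e:sink}
\Xi\ \text{ and }\ r^{-\nu_*}g(\Xi)\ \text{ are positive $C^3$ functions of }(r^{\nu_*},\alpha).
\end{equation}
By \eqref{e:corner}, $r^{1-\nu_*}\partial_z\cP$ is H\"older on each side, with a nonzero unstable limit at $0$. So $f'$ is $r^{\nu_*-1}$ times a positive H\"older function.

\textbf{2. Expansion.} This follows from Lemma~\ref{l:expand}, since $|d\Pi|$ is comparable to $|dz|$ on unstable vectors.

\textbf{3. Branches.} We have $f(0^+)=-z_*$, with $z_*/\xi_*$ close to $1$. No orbit keeps the sign of $z$ forever, by \eqref{e:V} and Proposition~\ref{p:trap}(2). So $f$ has no fixed point, $f(z)<z$ for $z>0$, and $I=[-z_*,z_*]$ is invariant. Since $r_1=o(z_*)$, the inner zone projects into $I$.

Let $0=y_0<y_1<\dots$ be the successive positive preimages of $0$. Outer steps change $z$ by a factor close to $1$, so $f^2(z_*)>r_1$. Each of the intervals $[f^2(z_*),f(z_*))$ and $[f(z_*),z_*)$ contains one of the $y_i$. Hence $y_2<z_*$. Also $(r_1,z_*)$ contains some $(y_i,y_{i+1})$, so one of its images contains $I_-$.

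\textbf{4. Covering.} We adapt Williams' argument \cite{W}. Regard an open interval as a curve in $\zeta=0$. Its images have unstable tangents, and we measure their length in $z$. By Lemma~\ref{l:expand}, some image crosses $z=0$. Keep the longer half, of length $a$. If $a\le\ell^2$, the first later image that crosses $z=0$ has length at least $3a$, and its longer half has length at least $3a/2$.

Repeating this, we obtain a curve on which $z$ runs over $\pm(0,\ell^2]$. At $r=\ell^2$ we have $r'\le4\ell^{1-\kappa}<r_1/2$. So the projection of the next image contains $\mp(r_1,z_*)$, and the previous step finishes the proof. \qed

\appendix

\section{Outward drift}\label{a:drift}
We prove Lemma~\ref{l:drift}. Uniqueness holds because solutions of the homogeneous equation decay along closed streamlines. Write $X_F=(F_y,-F_x)$. Then
\[
S\,D\bu\,S=-D\bu,\qquad S\bu=X_K,\qquad S\nabla H=-\nabla K .
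\]
Let $\Theta=\int_0^\infty e^{-t}K\circ\varphi^{-t}\,dt$. It is smooth in the open cell, where the derivatives of $\varphi^t$ grow subexponentially, and $\dot\Theta+\Theta=K$. The flow preserves area, so $Y=X_\Theta$ satisfies $\dot Y-D\bu\,Y+Y=X_K$. It follows that
\[
P=\tfrac12(SX_\Theta-\bu),\qquad \nabla H\cdot P=-\tfrac12\nabla K\cdot X_\Theta .
\]
Integrating over $H\ge h$ and applying Stokes' theorem, we get
\begin{equation}\label{e:stokes}
\int_h^1M=-\tfrac12\oint_{H=h}K\,d\Theta=-\tfrac12\oint_{H=h}\dot\Theta^2dt .
\end{equation}

Let $8L$ be the period of the streamline, and start time at $x=\pi/2$. The function $v=-\dot K=\sin^2x-\sin^2y$ is even, is positive on $(-L,L)$, and changes sign under a shift by $2L$. Let $\phi$ be the periodic solution of $\phi-\ddot\phi=v$. By symmetry $\phi(\pm L)=0$, and by the maximum principle $\phi>0$ on $(-L,L)$. Since $\dot\Theta=\dot\phi-\phi$, formula \eqref{e:stokes} gives
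\[
M=2\mathcal E',\qquad\text{where}\quad\mathcal E(h)=\int_{-L}^L(\dot\phi^2+\phi^2)\,dt=\int_{-L}^L\phi v\,dt .
\]
Differentiation and integration by parts give
\begin{equation}\label{e:hadamard}
\mathcal E'=2\int_{-L}^L\phi\,\partial_hv\,dt+2\dot\phi(L)^2L' .
\end{equation}

On $[0,L]$ write $v=(1-h^2)\cos\vartheta$, with $0\le\vartheta\le\pi/2$. Put $w=\sin^2x+\sin^2y=\sqrt{v^2+4h^2}$. From $\dot v=2Kw$ and $K^2=1+h^2-w$ we find
\[
\dot\vartheta^2=\frac{4w^2}{1+h^2+w}.
\]
At fixed $\vartheta$, the derivative $w_1=\partial w/\partial(h^2)$ satisfies $ww_1=2-(1-h^2)\cos^2\vartheta\ge1+h^2\ge w$. Therefore
\[
\frac{\partial\log\dot\vartheta^2}{\partial(h^2)}=\frac{2w_1}w-\frac{1+w_1}{1+h^2+w}>0 .
\]
So $L'<0$, and $\vartheta(t)$ increases with $h$. The latter gives $\partial_hv\le-2hv/(1-h^2)$. By \eqref{e:hadamard},
\[
\mathcal E'\le-\frac{4h}{1-h^2}\,\mathcal E<0 .
\]
As $h\to1$ we have $\vartheta\to2t$ and $\mathcal E\sim\frac\pi5(1-h)^2$. This gives the last assertion. \qed

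\section{Passage near a corner}\label{a:corner}
We prove Proposition~\ref{p:corner}. In components, \eqref{e:MR} reads
\[
\ddot x+k\dot x=\sin x\,(k\cos y+\beta\cos x),\qquad
\ddot y+k\dot y=\sin y\,(\beta\cos y-k\cos x).
\]
Consider the corner at the origin, approached along $x=0$, $0<y<\pi$. For $\delta=0$ the eigenvalues are $1,\,-1-k$ in the invariant $(x,\dot x)$-plane and $1-k,\,-1$ in the invariant $(y,\dot y)$-plane. At $\lambda_0$ the equation on the center manifold is $\dot y=-y^3/2+\dots$

\textbf{Local estimates.} We use Fenichel's coordinates \cite{F79}, of class $C^{200}$ in the variables and $\lambda$. Straighten a center-stable manifold to $\eta=0$, and change time so that $\dot\eta=\eta$. Then straighten a center-unstable manifold and the strong fibers in both manifolds. All choices can be made symmetric under the two reflections. The system becomes
\[
\dot\eta=\eta,\qquad\dot\xi=g(\xi)+\eta\,\mathbf b\cdot\bs,\qquad\dot\bs=\Lambda\bs,\qquad\bs\in\mathbb R^2 .
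\]
Here $\mathbf b$ and $\Lambda$ depend on all the variables, and $\Lambda=\mathrm{diag}(-1,-2)$ at the origin for $\lambda=\lambda_0$. The field $g$ satisfies assertion 1.

The following is a form of Deng's lemma \cite{D}. In a small box, consider the solution with $\eta=\pm\eta_1e^{t-T}$ for $0\le t\le T$ and initial values $\xi_0,\bs_0$. We have $|\bs(t)|\le e^{-0.999t}$, and so $|\eta\bs|\le e^{-0.999T}$. Gronwall's inequality gives
\[
\Delta:=\big(\xi(T)-g^T(\xi_0),\ \bs(T)\big)=O(e^{-0.998T}).
\]
If the box is small, solutions of the linearized $(\xi,\bs)$-equations grow at rate at most $0.001$. By induction, the derivatives of order $i\le100$ of $\Delta$ and $g^T(\xi_0)$ in $(T,\xi_0,\bs_0,\lambda)$ are $O(e^{0.002iT})$. Interpolate between orders $0$ and $100$ on unit intervals of $T$. The derivatives of $\Delta$ of order at most $3$ are then $O(e^{-0.95T})$.

\textbf{Entrance.} Carry the section into the box by the flow over a fixed time. The preimage of $\eta=0$ is a graph $H=\phi(\bp,\lambda)$. Indeed, at $\lambda_0$ variations in $H$ grow like $e^t$, while those tangent to $\eta=0$ grow subexponentially. By symmetry $\phi(0,\lambda)=0$. Put $z=H-\phi$. Then $T=\log(1/r)+t_0$, with $t_0$ smooth in $(z,\bp,\lambda)$. This gives the direction of the turn, the passage time and assertion 5.

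Let $\alpha(\bp,\lambda)$ be the value of $g^{t_0}(\xi_0)$ at $z=0$, and let $q$ be the component of $\bp$ across the edge. For $\delta=0$, the fluid trajectory along the edge is the strong stable curve of the corner in the invariant plane. Hence $\alpha$ vanishes at $\bp=0$, with nonzero derivative in the component of $\bp$ along the edge. So $(z,\alpha,q)$ are coordinates, and
\[
\big(\xi(T),\bs(T)\big)=\big(g^{\log(1/r)}(\alpha),0\big)+O(r^{0.9})
\]
together with three derivatives.

\textbf{Exit.} The passage from $\eta=\pm\eta_1$ to the next section is smooth. By reflection in the outgoing edge, its restriction to $\bs=0$ has $z',q'$ odd in $\xi$ and $\alpha'$ even. We show below that $\partial z'/\partial\xi\ne0$. So we may take $-z'$, computed for the left turn, as the coordinate on the center line. This changes $g$ and $\alpha$ by an odd diffeomorphism and preserves assertion 1.

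We obtain \eqref{e:corner} with the stated bounds on $E$, and assertion 4 holds by symmetry. If $\alpha=q=\delta=0$, then $\bp\equiv0$ and $z=H$ is conserved, so $E=0$. In particular $\alpha_0$, the value of $\alpha$ on the strong unstable separatrix of the previous corner, vanishes at $\delta=0$.

\textbf{The two coefficients.} We compute at $\lambda_0$, with $\xi$ normalized by $d\xi=dy$ on the center eigenvector. Variations of $\xi$ are then constant along both separatrices in the box.

On the outgoing edge $\cos x=-\tanh t$, and variations of $(y,p_2)$ satisfy
\[
\dot{\hat y}=\hat y\tanh t+\hat p,\qquad\dot{\hat p}=-(1+\tanh t)\,\hat p .
\]
The linear form $\lim_{t\to\infty}\hat y\sech t$ equals $dz'$. Indeed, both vanish on the tangent to the next center-stable manifold, and they agree when $\hat p=0$. The variation $\partial_\xi$ has $(\hat y,\hat p)\to(1,1)$ as $t\to-\infty$. So $\hat p=\frac12e^{-t}\sech t$ and
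\[
\frac{\partial z'}{\partial\xi}=\frac12\int_{\mathbb R}e^{-t}\sech^2t\,dt=\frac\pi2 .
\]

On the incoming edge $\cos y=\tanh t$. The derivative in $\delta$ of the separatrix coming from the previous corner satisfies
\[
\dot{\hat y}=-\hat y\tanh t+\hat p,\qquad\frac d{dt}\big(\hat p\,e^t\sech t\big)=-e^t\sech^2t\,\tanh t ,
\]
and is bounded in the past. The last expression has integral $-\pi/2$. So $\hat p$ and $\hat y$ tend to $-\pi/4$ as $t\to\infty$. In the final coordinate, $\partial_\delta\alpha_0=(-\frac\pi2)(-\frac\pi4)=\pi^2/8$. This is assertion 2. \qed

\section{The stable foliation}\label{a:foliation}
We use the graph transform, as is customary for Lorenz maps \cite{Ry}. The parameters are fixed, with $\kappa>0$. Write $\cP=(F,G)$ in the coordinates $X=(s,\zeta)$, and give $Q$ its path metric. For a field of covectors $\theta$ with $|\theta|\le1$, the pullback of $ds-\theta\,d\zeta$ is proportional to $ds-(\mathcal T\theta)\,d\zeta$, where
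\[
\mathcal T\theta(X)=\Psi\big(X,\theta(\cP X)\big),\qquad
\Psi(X,\theta)=\frac{\theta G_\zeta-F_\zeta}{F_s-\theta G_s}.
\]
Set $\mathcal T\theta=0$ on $z=0$. By Lemma~\ref{l:cones}, the three quantities
\[
|\Psi|,\qquad\|\partial_\theta\Psi\|,\qquad\|\partial_\theta\Psi\|\,\|D\cP\|
\]
are at most $Cr_0^{0.05}\le1/4$. In particular $\mathcal T$ is a contraction in the uniform norm.

Near $z=0$, substitute \eqref{e:corner} into $ds'-\theta\,d\zeta'$. The result is $A\,d\Xi+\mathbf A\cdot d\mathcal R$, where $\mathcal R=(z,0,0)+E$. The coefficients are smooth in $(\Xi,\mathcal R,\theta)$, and $|A|\ge1/(2\rho')$ by \eqref{e:size}. Since
\[
d\Xi=-\frac{g(\Xi)}z\Big(dz-\frac{z\,d\alpha}{g(\alpha)}\Big),
\]
formula \eqref{e:sink} and Proposition~\ref{p:corner}(3) give
\begin{equation}\label{e:Psi}
\Psi(X,\theta)=\theta_0(X)+O(r^{1.8}),
\end{equation}
together with two derivatives in $(\log r,\zeta,\theta)$. Here $\theta_0$ is the slope defined by $dz=z\,d\alpha/g(\alpha)$. It is smooth across $z=0$ and vanishes there. We also have $\|D\cP\|=O(r^{-1})$ and $\|D^2\cP\|=O(r^{-2})$.

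It follows that $\mathcal T$ preserves $C^1$, with $\|D\mathcal T\theta\|\le\frac14\|D\theta\|+K_1$ for a constant $K_1$. By \eqref{e:Psi} we can choose $b\in(0,0.8)$ so small that $\|\partial_\theta\Psi\|\|D\cP\|^{1+b}\le1/2$ everywhere. If $\|D\theta\|\le2K_1$, the H\"older seminorms then satisfy
\[
[D\mathcal T\theta]_b\le\tfrac34[D\theta]_b+K_2 .
\]
For two points whose distance is less than a small multiple of $r$, this follows from the chain rule. The terms not involving the increment of $D\theta$ have Lipschitz constant $O(r^{-0.2})$. For the other pairs it follows from $D(\mathcal T\theta-\theta_0)=O(r^{0.8})$ near $z=0$ and the $C^1$ bound elsewhere.

So the sequence $\mathcal T^n0$ is bounded in $C^{1+b}$, and it converges in $C^1$ to the fixed point of $\mathcal T$. The Frobenius integrability condition is preserved by pullbacks and by $C^1$ limits. Hence the fixed point defines an invariant $C^{1+b}$ foliation. It has $z=0$ as a leaf, and it is symmetric by uniqueness. \qed

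\end{document}
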